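# STABLY TRANSITIVE EXTENSIONS BY AMENABLE LIE GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove the stable transitivity conjecture of Melbourne, Niţică and Török for every connected amenable Lie group. Over a hyperbolic basic set, a $C^r$ cocycle with values in such a group is either cohomologous to one with values in a proper subsemigroup with interior, or is a limit of cocycles whose skew products are stably transitive. This covers the Euclidean group $SE(3)$ and all connected nilpotent and solvable groups. The proof combines the two cocycles of the homoclinic relation with a construction of recurrent orbits. An example with fiber $SL(2,\mathbb R)$ shows that the conjecture, as stated, does not hold for all Lie groups.

*2020 Mathematics Subject Classification.* Primary: 37D20, 37D30. Secondary: 22E25, 37A20, 37B10.

## 1. INTRODUCTION

An extension of a hyperbolic basic set by a compact connected Lie group is typically transitive, and it remains so when the cocycle is perturbed [5]. For a noncompact fiber there is an evident obstruction: up to cohomology, the cocycle may take its values in a proper subsemigroup with nonempty interior. Melbourne, Niţică and Török [11] conjectured that for every connected Lie group the transitive cocycles contain an open and dense subset of those which are not obstructed in this way. We prove this (Theorem 5.1) for all connected *amenable* Lie groups, i.e. those which are compact modulo their solvable radical. The cocycles may have any smoothness $r>0$, and no partial hyperbolicity of the skew product is assumed.

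The conjecture has so far been approached one family of groups at a time; see the survey [17]. Vector groups were treated by Niţică and Pollicott [15] and by Field, Melbourne and Török [5]. The Euclidean groups $SE(n)$ with $n$ even were treated in [10, 11, 12], and the Heisenberg groups in [14, 16]. For odd $n$ the transitive $SE(n)$-cocycles were shown to be residual [13], but the existence of an open and dense set of them was left open. The difficulty is that a typical element of $SE(3)$ is a screw motion, whose powers never return near the identity. As far as we know, the conjecture was also open for general nilpotent groups and for solvable groups of exponential growth.

Our starting point is the work of Petersen and Schmidt [18] on symmetric Gibbs measures. They attach to a group-valued function on a subshift two cocycles $\mathcal J_+$ and $\mathcal J_-$ of the homoclinic relation, which record the effect of a finite coordinate change on the future and on the past. They then control invariant sets by making such changes far from the origin. A remote change acts through a conjugation, which they remove by using recurrence in a finite quotient of the group. For a Lie group the recurrence has to come from the skew product itself. Granted this, their scheme gives a criterion for transitivity (Theorem 3.1), which is a form of a classical argument of Brin [4].

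The main work is to produce the recurrence (Theorem 4.1). Invariant measures of the base are of little help, since random walks on most of these groups are transient. Instead we steer orbits, one quotient of the group at a time, using transitivity in each quotient to control the drift in the next. Amenability shows that the steering can fail only because of a homomorphism to the affine group of the line. The subsemigroups which appear in this way are those in Lawson's classification [9], although we do not use that classification.

Some hypothesis on the group is needed: Example 6.4 disproves the conjecture for $SL(2,\mathbb R)$ over a toral automorphism. That example is of a topological nature. We do not decide what happens for nonamenable groups over zero-dimensional basic sets.

## 2. BACKGROUND

2.1. **Cocycles over basic sets.** Let $f$ be a $C^2$ diffeomorphism of a compact manifold $X$. Let $\Lambda$ be an infinite *basic set*, i.e. a compact, transitive, locally maximal hyperbolic set. Fix $\theta\in(0,1)$ such that its local stable and unstable manifolds contract like $O(\theta^n)$ under $f^n$ and $f^{-n}$, respectively. Fix $r>0$ and put $\alpha=\min(r,1)$. As in [5], $C^1$ is to be read as Lipschitz.

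For a connected Lie group $G$ and $\beta\in C^r(X,G)$ put
$$\beta_0=1,\qquad \beta_n(x)=\beta(f^{n-1}x)\cdots\beta(x),\qquad \beta_{-n}(x)=\beta_n(f^{-n}x)^{-1}\qquad(n\ge1).$$
The *extension* $F(x,g)=(fx,\beta(x)g)$ of $\Lambda$ commutes with right translations of $G$. It is *transitive* if the forward orbit of every nonempty open set is dense. We call $\beta$ *stably transitive* if all $C^r$-nearby cocycles have transitive extensions.

We say that $\beta$ is *cohomologous into* $S\subset G$ if there is a continuous $u:\Lambda\to G$ with $u(fx)\beta(x)u(x)^{-1}\in S$ for all $x\in\Lambda$. We call $\beta$ *obstructed* if this holds for a proper subsemigroup $S$ with nonempty interior. Every such $S$ lies in a maximal one [7], so this is the obstruction of [11]. Such an $S$ is not dense, for otherwise each set $g(\operatorname{int}S)^{-1}$ would meet $S$, giving $g\in S$. Since $\Lambda\times\operatorname{int}S$ is forward invariant for the cohomologous cocycle, an obstructed cocycle is not transitive.

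We use three known results about infinite basic sets.

(F1) If a Hölder function $\varphi$ has nonnegative sum on every periodic orbit, then $\varphi+U-U\circ f\ge0$ for some continuous $U$ [2].

(F2) The measures on periodic orbits are dense in the invariant probability measures [21].

(F3) For every torus $\mathbb T^m$, the transitive cocycles contain an open and dense subset of $C^r(X,\mathbb T^m)$ [5].

2.2. **Amenable groups.** Let $G$ be connected and amenable. Every continuous affine action of $G$ on a nonempty compact convex set has a fixed point. Also, every irreducible real representation of $G$ acts by similarities of some Euclidean norm, because the image of the Lie algebra is reductive with compact semisimple part.

Let $\mathrm{Aff}$ denote the group of maps $s\mapsto as+b$ of $\mathbb R$ with $a>0$. It contains $\mathbb R$ as the group of translations.

**Lemma 2.1.** *There are closed connected normal subgroups $N_0\supset N_1\supset\dots\supset N_s=\{1\}$ of $G$ with the following properties.*

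(1) *Every continuous homomorphism $G\to\mathrm{Aff}$ is trivial on $N_0$.*

(2) *$G/N_0=\mathbb R^q\ltimes E$. Here $E=\bigoplus_\chi E_\chi$ is a vector group, $\chi$ runs through finitely many nonzero linear forms on $\mathbb R^q$, and $\tau\in\mathbb R^q$ acts on $E_\chi$ as $e^{\chi(\tau)}$.*

(3) *Each $N_i/N_{i+1}$ is either compact or a vector group on which $G$ acts irreducibly.*

*Proof.* Let $N_0$ be the identity component of the intersection of the kernels in (1). Finitely many of these homomorphisms give a map of $G/N_0$ into a power of $\mathrm{Aff}$ with discrete kernel. Connected subgroups of that power are simply connected, so the map is injective and $G/N_0$ is simply connected.

The derived algebra $\mathfrak e$ of $G/N_0$ consists of translations, and the adjoint action on it is diagonal with nonzero weights. Choose $Y$ on which none of these weights vanishes. Then $\ker\operatorname{ad}Y$ is an abelian complement to $\mathfrak e$, which proves (2).

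For (3), consider a nontrivial closed connected normal subgroup of $G$. If it is semisimple, it is compact. Otherwise the closed derived series of its radical has a last nontrivial term, which is connected, abelian and normal in $G$. This term contains either a nontrivial torus normal in $G$ or an irreducible vector subgroup. Divide by the subgroup so found and repeat. □

We write $e^\tau$ for the action of $\tau$ on $E$. We write $v(x)\cdot t(x)$ for the image of $\beta(x)$ in $G/N_0$, where $v(x)\in E$ and $t(x)\in\mathbb R^q$, and $t_n(x)$ for the image of $\beta_n(x)$ in $\mathbb R^q$. For $n\ge0$ the image of $\beta_n(x)$ in $G/N_0$ is
$$t_n(x)\cdot\sum_{j=0}^{n-1}e^{-t_{j+1}(x)}v(f^jx). \tag{2.1}$$

The *rotation vector* of a point $p$ of period $P$ is $t_P(p)/P$. The similarity ratios of the composition factors of $\operatorname{Ad}$ are homomorphisms, so they factor through $\mathbb R^q$. Hence every eigenvalue $\zeta$ of $\operatorname{Ad}\beta_P(p)$ satisfies
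$$\big|\log|\zeta|\big|\le C|t_P(p)|, \tag{2.2}$$
where $C$ depends only on $G$.

2.3. **Horseshoes and bunching.** A *horseshoe* is an infinite, totally disconnected basic subset of $\Lambda$. We identify it with an irreducible subshift of finite type. Two of its points are *$L$-close* if their coordinates agree on $[-L,L]$.

Put $\varepsilon=\frac\alpha2\log(1/\theta)$. We call $\beta$ *bunched* on a compact invariant set $K$ if, for some $n\geq1$,
$$\|\operatorname{Ad}\beta_n(x)^{\pm1}\|<e^{\varepsilon n}\qquad\text{for all }x\in K.$$
This property persists for nearby cocycles and for invariant sets in a small neighborhood of $K$. It also passes to quotients of $G$.

**Lemma 2.2.** *Let $K\subset\Lambda$ be infinite, compact, totally disconnected, invariant and chain transitive. Suppose that $K$ consists of a compact invariant set $K_0$, on which $\beta$ is bunched, and of finitely many orbits whose limit sets lie in $K_0$. Then $K$ is contained in a horseshoe on which $\beta$ is bunched.*

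*Proof.* The uniform growth rate of a continuous subadditive sequence is the supremum of its growth rates with respect to ergodic measures [20]. Every invariant probability measure on $K$ lives on $K_0$, so $\beta$ is bunched on $K$.

Every neighborhood of a zero-dimensional hyperbolic set contains a zero-dimensional locally maximal hyperbolic set containing it [1]. Take a small neighborhood of $K$, and then the basic piece of the resulting set which contains $K$. This piece lies in $\Lambda$ by local maximality. □

## 3. THE COCYCLES OF THE HOMOCLINIC RELATION

In this section $G$ is any connected Lie group, and $\beta$ is bunched on a horseshoe $\Sigma$. For points with the same future ($x_n=y_n$ for $n\ge0$), respectively the same past ($x_n=y_n$ for $n\le0$), put
$$\mathcal J_+(x,y)=\lim_{n\to\infty}\beta_n(y)^{-1}\beta_n(x),\qquad \mathcal J_-(x,y)=\lim_{n\to\infty}\beta_{-n}(y)^{-1}\beta_{-n}(x).$$
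Consecutive terms of the first sequence differ by the left factor
$$\beta_n(y)^{-1}\big[\beta(f^ny)^{-1}\beta(f^nx)\big]\beta_n(y),$$
which is within $O(e^{\varepsilon n}\theta^{\alpha n})$ of $1$. The second sequence behaves in the same way, so both converge uniformly. Thus $\mathcal J_\pm$ are continuous on these compact sets of pairs, equal $1$ on the diagonal, and depend continuously on $\beta$ in the $C^\alpha$ topology.

The limits also exist for points which agree only eventually in the relevant direction, and
$$\mathcal J_\pm(y,z)\mathcal J_\pm(x,y)=\mathcal J_\pm(x,z),\qquad \mathcal J_\pm(fx,fy)\beta(x)=\beta(y)\mathcal J_\pm(x,y). \tag{3.1}$$
In particular both are cocycles of the *homoclinic relation*, in which equivalent points differ in finitely many coordinates.

Fix $p\in\Sigma$ of least period $P$. Let $\Delta$ be the closure of the group of all products
$$\mathcal J_\pm(x^{m-1},x^m)\cdots\mathcal J_\pm(x^0,x^1),$$
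where $x^0=x^m=p$, all $x^i$ are homoclinic to $p$, and the signs are arbitrary.

**Theorem 3.1.** *If $\Delta=G$ and every point of $\Sigma\times G$ is nonwandering, then $F$ is transitive on $\Sigma\times G$.*

*Proof.* Let $W$ be the interior of the closure of the forward orbit of a nonempty open set. Then $FW\subset W$. The open set $W\setminus\overline{FW}$ is wandering, hence empty. Since $W$ and $FW$ are the interiors of their closures, $FW=W$.

Let $\gamma$ be a finite coordinate change, defined on a cylinder $Q$. It has two lifts
$$\gamma_\pm(x,g)=(\gamma x,\mathcal J_\pm(x,\gamma x)g),$$
and both are homeomorphisms of $Q\times G$ onto $\gamma Q\times G$.

Suppose that $(x,g)\in W\cap(Q\times G)$ is forward recurrent. By (3.1),
$$F^n\gamma_+(x,g)=\big(f^n\gamma x,\ \mathcal J_+(f^nx,f^n\gamma x)\beta_n(x)g\big),$$
and $\mathcal J_+(f^nx,f^n\gamma x)\to1$. Along the return times this sequence therefore converges to $(x,g)$, whence $\gamma_+(x,g)\in W$. Recurrent points are dense by Baire's theorem. So $\gamma_+$ maps $W\cap(Q\times G)$ onto an open subset of $\overline W$, that is, into $W$. Backward recurrence gives the same conclusion for $\gamma_-$.

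The fiber of $W$ over $p$ is thus open and invariant under a dense subgroup, so it is empty or all of $G$. The same alternative then holds simultaneously over all points homoclinic to points of the orbit of $p$. These points are dense in $\Sigma$. As $W$ is open and nonempty, it is dense. □

**Theorem 3.2.** *Let $\mathcal N\subset C^r(X,G)$ be an open set of cocycles which are bunched on $\Sigma$. Then $\Delta=G$ on an open and dense subset of $\mathcal N$.*

The proof uses a lemma in the tradition of Zassenhaus and Kuranishi [8]; compare [3]. Put $d=\dim G$ and $A=G/\overline{[G,G]}$.

**Lemma 3.3.** *There is a neighborhood $\Omega_0$ of $1$ with the following property. If a closed subgroup $H$ has dense image in $A$ and contains $g_1,\dots,g_d\in\Omega_0$ whose logarithms form a basis of $\mathfrak g$, then $H=G$.*

*Proof.* Let $\Omega_0$ be the exponential of a small ball. We may assume that $|\log[g,h]|\le\frac12|\log h|$ for $g,h\in\Omega_0$, and that $\operatorname{ad}\log g$ is given by the logarithmic series in $\operatorname{Ad}g-1$.

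The Lie algebra $\mathfrak h$ of $H$ is invariant under each $\operatorname{Ad}g_i$, hence under each $\operatorname{ad}\log g_i$. So it is an ideal. The commutators $[g_{i_1},[g_{i_2},\dots,g_{i_m}]\cdots]$ of weight $m$ tend to $1$ as $m\to\infty$. For large $m$ they lie in the identity component $H^0$, and so act trivially on $\mathfrak g/\mathfrak h$.

We claim that $\mathfrak g/\mathfrak k$ is nilpotent whenever $\mathfrak k$ is an ideal and all commutators of some weight $m$ act trivially on $\mathfrak g/\mathfrak k$. This is clear for $m=1$. For $m>1$, let $z$ have weight $m-1$. On $\mathfrak g/\mathfrak k$ the operator $\operatorname{Ad}z$ commutes with each $\operatorname{Ad}g_i$, so $\operatorname{ad}\log z$ commutes with each $\operatorname{ad}\log g_i$. Hence $\log z$ projects into the second center $\mathfrak k'/\mathfrak k$, and $z$ acts trivially on $\mathfrak g/\mathfrak k'$. Induction proves the claim.

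Thus $G/H^0$ is nilpotent, and we may assume that $G$ itself is. We use induction on the length of the closed lower central series, the abelian case being trivial. If $Z$ is its last nontrivial term, then $HZ$ is dense by induction. As $Z$ is central, $[H,H]=[HZ,HZ]$ is dense in $[G,G]$. So $H\supset\overline{[G,G]}$, and $H=G$. □

*Proof of Theorem 3.2.* We show that each hypothesis of Lemma 3.3 holds for $H=\Delta$ on an open and dense set.

Write $A=\mathbb R^a\times\mathbb T^b$, and let $(s,z)$ be the image of $\beta$ in $A$. By (F3), applied to $\Sigma$, the cocycle $(s\bmod1,z)$ is stably transitive for an open and dense set of $\beta$. Here we use that small perturbations in $\mathbb T^{a+b}$ lift to small perturbations in $G$.

Take such a $\beta$, and suppose that a nontrivial character $e^{2\pi i\xi\cdot s}z^k$ of $A$ is trivial on $\Delta$. Replace $s$ by $Ts$ and $\xi$ by $(T^{-1})^*\xi$, with $T$ a linear map near the identity chosen to make $\xi$ rational. Passing to a power of the character, we obtain a stably transitive torus cocycle and a nontrivial character of the torus whose composition $\zeta$ satisfies $\mathcal J_+=\mathcal J_-$ on the homoclinic class of $p$.

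On this class put $u(x)=\mathcal J_+(p,x)$, computed for $\zeta$. If $x,x'$ are close and $w$ has the future of $x$ and the past of $x'$, then
$$u(x')/u(x)=\mathcal J_+(x,w)\mathcal J_-(w,x')$$
is near $1$. So $u$ extends continuously to the closure $\Sigma_p$ of the class, which is a cyclic component of $\Sigma$. By (3.1),
$$\zeta_P(x)=c\,u(f^Px)/u(x),\qquad c=\zeta_P(p).$$
Multiplying the torus cocycle by a constant near $1$, we make $c$ a root of unity without changing $u$. The function $(x,\omega)\mapsto\omega/u(x)$ on $\Sigma_p\times\mathbb T$ then takes only finitely many values along any orbit of the extension by $\zeta$. This contradicts stable transitivity. Hence $\Delta$ has dense image in $A$.

The existence of suitable $g_1,\dots,g_d$ among the products defining $\Delta$ is an open condition. To see that it is dense, take $y\ne p$ homoclinic to $p$, and large distinct integers $n_0,\dots,n_d$. Put $y^0=f^{n_0P}y$ and $y^i=f^{-n_iP}y$ for $1\le i\le d$. Let $w^i$ have the past of $y^0$ and the future of $y^i$. All these points are near $p$, so
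$$g_i=\mathcal J_+(y^0,p)\,\mathcal J_-(w^i,y^0)\,\mathcal J_+(y^i,w^i)\,\mathcal J_-(p,y^i)$$
lies in the interior of $\Omega_0$.

The orbits of $p,y,w^1,\dots,w^d$ are distinct, and each $w^i$ is isolated in their union. Choose smooth bump functions $\varphi_i$ with disjoint supports, equal to $1$ at $w^i$ and to $0$ at all other points of this union. Replacing $\beta$ by $\beta\exp(\sum\varphi_iY_i)$ multiplies $\mathcal J_+(y^i,w^i)$ on the left by $\exp(-Y_i)$ and changes no other factor. Arbitrarily small $Y_i$ therefore make the $\log g_i$ a basis. □

## 4. RECURRENCE OF EXTENSIONS OF HORSESHOES

From now on $G$ is amenable, and we use the notation of Section 2.2. A family of vectors *positively spans* a vector space if every nonzero linear form is negative on one of them. In that case a finite subfamily has the same property, and the property survives small perturbations.

A point $x$ is *$\chi$-crossing* if it is backward asymptotic to a periodic orbit on whose rotation vector $\chi$ is negative, and forward asymptotic to one on whose rotation vector $\chi$ is positive. Then $e^{-\chi(t_n(x))}$ decays exponentially as $n\to\pm\infty$, and we put
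$$D_\chi(x)=\sum_{j\in\mathbb Z}e^{-\chi(t_{j+1}(x))}v_\chi(f^jx)\in E_\chi, \tag{4.1}$$
where $v_\chi$ is the $E_\chi$-component of $v$. For fixed $x$ this vector depends continuously on $\beta$.

**Theorem 4.1.** *Let $\beta$ be bunched on a horseshoe $\Sigma$, with $\Delta=G$. Suppose that*

(D1) *the rotation vectors of the periodic points of $\Sigma$ positively span $\mathbb R^q$, and*

(D2) *for each $\chi$, the vectors $D_\chi(x)$, with $x\in\Sigma$ $\chi$-crossing, positively span $E_\chi$.*

*Then $F$ is transitive on $\Sigma\times G$.*

We need some terminology and four lemmas. Points of $\Sigma\times G$ will be called *states*. A *move* from $(x,g)$ consists in choosing $y$ with the same past as $x$ and an integer $n\ge0$, and passing to
$$F^n\big(y,\mathcal J_-(x,y)g\big).$$
Its *value* is $\beta_n(y)\mathcal J_-(x,y)$. Moves commute with right translations. By (3.1), a succession of moves is again a move.

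We call $F$ *returning* if there are $x^0\in\Sigma$ and a compact $K\subset G$ such that, from every state which can be reached from $(x^0,1)$, some move leads into $\Sigma\times K$.

**Lemma 4.2.** *Let $\Omega$ be a neighborhood of $1$. For all large $L$ the following holds. If a move from $x$ to $x'$ has value $h$, and $\tilde x$ is $L$-close to $x$, then some move from $\tilde x$ has value in $\Omega h\Omega$ and ends $L$-close to $x'$.*

*Proof.* Let the given move use $y$ and $n$. Let $\tilde y$ have the past of $\tilde x$ and the future of $y$. By (3.1), the move using $\tilde y$ and $n$ has value
$$\mathcal J_+(f^ny,f^n\tilde y)\cdot h\cdot\mathcal J_-(x,y)^{-1}\mathcal J_+(\tilde y,y)\mathcal J_-(\tilde x,\tilde y).$$
The factors on either side of $h$ tend to $1$ uniformly as $L\to\infty$. □

**Lemma 4.3.** (1) *If $F$ is transitive, then the states which can be reached from any given state are dense.*

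(2) *If $F$ is returning, then every state is nonwandering.*

*Proof.* (1) Given $x$ and a state $(y,h)$, transitivity provides $\tilde x$ arbitrarily near $x$ and $n$ with $(f^n\tilde x,\beta_n(\tilde x))$ arbitrarily near $(y,h)$. Lemma 4.2 transfers this move to $x$.

(2) Fix a cylinder $Q$ on the coordinates $[-L,L]$, with $L$ large. By irreducibility, from $\Sigma\times K$ we can move in bounded time into $Q\times K'$, where $K'$ is compact. Starting at $(x^0,1)$, repeat the following steps: move into $\Sigma\times K$, move into $Q\times K'$, and apply $F^L$.

This yields states $(x^i,g_i)\in Q\times K'$. For $i<j$, the move from the $i$-th to the $j$-th uses some $n\ge L$ and a point $y$ which agrees with $x^i$ on $(-\infty,L]$. Choose $i<j$ with $g_jg_i^{-1}$ near $1$. Then $y$ and $f^ny$ lie in $Q$, and
$$\beta_n(y)=g_jg_i^{-1}\mathcal J_-(x^i,y)^{-1}$$
is near $1$. This proves (2). □

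In the next lemma $V$ is a closed normal vector subgroup of $G$, written additively, and $\rho(g)u=gug^{-1}$ for $u\in V$. We fix a symmetric, open, relatively compact neighborhood $\Omega$ of $1$. A *maneuver* is a nonempty bounded set $Z\subset V$ such that from every state in $\Sigma\times\Omega$ some move leads into $\Sigma\times\Omega Z$.

**Lemma 4.4.** *Suppose that the extension of $\Sigma$ by $G/V$ is transitive.*

(1) *For every compact $K\subset G$ and every $L$ there is a bounded $B\subset V$ with the following property. For all $g,k\in K$, $h\in G$, $u\in V$ and $x,y\in\Sigma$, some move leads from $(x,ghu)$ to a state which is $L$-close to $y$ and has fiber coordinate in*
$$\Omega\,kh\,\big(u+\rho(h)^{-1}B\big). \tag{4.2}$$

(2) *If for every nonzero linear form $\ell$ on $V$ there is a maneuver $Z$ with $\sup_Z\ell<0$, then $F$ is returning.*

*Proof.* (1) By right translation we may take $h=1$ and $u=0$. For fixed $(x,y,g,k)$, Lemma 4.3(1) for $G/V$ gives a move ending $L$-close to $y$ with fiber coordinate in $\Omega kb$, for some $b\in V$. By Lemma 4.2 the same $b$ serves for all nearby quadruples. Now use compactness.

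(2) By compactness of the unit sphere, there are $c>0$ and finitely many maneuvers such that each unit form is at most $-c$ on one of them. Any state can be moved to one with fiber coordinate in $\Omega u$, for some $u\in V$. Use the maneuver belonging to the form $\langle u/|u|,\cdot\rangle$. It replaces $u$ by some $u'$ with
$$|u'|^2\le|u|^2-2c|u|+C.$$
Repeating this, we bring $u$ into a fixed ball. □

The last lemma uses the fixed point property of $G$. Fix a right-invariant Riemannian metric on $G$, with closed unit ball $K_1$ about $1$.

**Lemma 4.5.** *Let $V\cong\mathbb R$ be a closed normal subgroup on which $g$ acts as $e^{\chi(g)}$, where $\chi$ may be zero. Suppose that every continuous homomorphism $G\to\mathrm{Aff}$ is trivial on $V$. Then for every $R>0$ there is a chain $1=k_0,k_1,\dots,k_m=u\in V$, with $k_{j+1}k_j^{-1}\in K_1$ and $u$ of either prescribed sign, such that*
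$$|u|>R\sum_{j<m}e^{-\chi(k_j)}.$$

*Proof.* Multiply the line element by $e^{-\chi(g)}$, and call the resulting distance $d_\chi$. Right translation by $k$ multiplies $d_\chi$ by $e^{-\chi(k)}$. Right translations by $V$ are therefore isometries.

Suppose that $|u|\le C\,d_\chi(1,u)$ for all $u\in V$. Let $\mathcal K$ be the set of $C$-Lipschitz functions $\varphi$ on $(G,d_\chi)$ with
$$\varphi(1)=0,\qquad \varphi(gu)=\varphi(g)+u\quad(u\in V).$$
This set contains $g\mapsto\inf_{u\in V}\big(u+Cd_\chi(u,g)\big)$. It is convex, and it is compact for locally uniform convergence. The formula
$$(k\varphi)(g)=e^{\chi(k)}\big(\varphi(gk)-\varphi(k)\big)$$
defines a continuous affine action of $G$ on $\mathcal K$.

If $\varphi$ is a fixed point, then $b=e^\chi\varphi$ satisfies $b(gk)=b(g)+e^{\chi(g)}b(k)$. So $g\mapsto(s\mapsto e^{\chi(g)}s+b(g))$ is a homomorphism to $\mathrm{Aff}$ which is nontrivial on $V$. This is excluded.

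Hence $|u|/d_\chi(1,u)$ is unbounded. Since $d_\chi(1,nu)\le|n|\,d_\chi(1,u)$ for $n\in\mathbb Z$, the ratio $|u|/(1+d_\chi(1,u))$ is unbounded for each sign of $u$. Take a path from $1$ to $u$ of nearly minimal $d_\chi$-length. Cut it into pieces of length one in the original metric, the last piece possibly shorter. The division points satisfy
$$\sum_{j<m}e^{-\chi(k_j)}\le C'\big(1+d_\chi(1,u)\big),$$
where $C'$ does not depend on $u$. □

*Proof of Theorem 4.1.* We pass successively through the quotients
$$\{1\},\quad \mathbb R^q,\quad G/N_0,\quad G/N_1,\quad\dots,\quad G/N_s=G.$$
The image of $\Delta$ is dense in each. By Theorem 3.1 and Lemma 4.3(2), it suffices to show that each extension is returning, given that the preceding one is transitive. At each stage we rename the current group $G$ and call the kernel of the step $V$. In each case $L$ is chosen for $\Omega$ as in Lemma 4.2.

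*Case 1: $V$ is compact.* By Lemma 4.3(1), every state can be moved into $\Sigma\times\overline\Omega V$.

*Case 2: $V=G=\mathbb R^q$.* Given $\ell\ne0$, choose by (D1) a periodic point $y$, of period $n$, with $\ell(t_n(y))<0$. Move $L$-close to $y$, and follow its orbit for $m$ periods by Lemma 4.2. The fiber coordinate becomes $mt_n(y)+O(1)$. For large $m$ this gives the maneuver required in Lemma 4.4(2).

*Case 3: $G=\mathbb R^q\ltimes E$ and $V=E$.* Write a fiber coordinate as $\tau\cdot u$, and call $\tau$ its *height* and $u$ its *offset*. A move with value $\tau'\cdot u'$, made at height $\tau$, changes the offset by $e^{-\tau}u'$. Let $C_0$ bound the heights in $\Omega$.

Repeated use of (4.2) lets us *travel* along a line segment in $\mathbb R^q$ in steps of length one, the last possibly shorter. We may start within $3C_0$ of its initial point. We arrive within $C_0$ of its endpoint, and $L$-close to any prescribed point of $\Sigma$. A step at $\tau$ changes the $E_\chi$-component of the offset by $O(e^{-\chi(\tau)})$.

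First fix $\chi$, a nonzero form $\ell_\chi$ on $E_\chi$, and $R>0$. We construct a *round trip*. This starts from any state of height at most $C_0$, ends at such a state, and changes the offset by a bounded vector $\delta$ with $\ell_\chi(\delta_\chi)\le-R$.

By (D2), choose $x\in\Sigma$ with $\ell_\chi(D_\chi(x))<0$. Choose $\tau$ with $T=e^{-\chi(\tau)}$ large, and then a large integer $n$. The round trip has three parts:

(a) travel from $0$ to $\tau+t_{-n}(x)$, arriving $L$-close to $f^{-n}x$;

(b) make a move with value in $\Omega\beta_{2n}(f^{-n}x)\Omega$, using Lemma 4.2;

(c) travel from $\tau+t_n(x)$ to $0$.

The vectors $t_{\pm n}(x)/n$ converge to limits on which $\chi$ is positive. For large $n$, therefore, $\chi$ increases away from $0$ along both segments at a rate bounded below independently of $T$. Parts (a) and (c) thus contribute $O(1)$ to $\delta_\chi$, uniformly in $T$.

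By (2.1), part (b) contributes
$$\kappa T\sum_{j=-n}^{n-1}e^{-\chi(t_{j+1}(x))}v_\chi(f^jx)+O\big(Te^{-\chi(t_{-n}(x))}+Te^{-\chi(t_n(x))}\big).$$
Here $\kappa$ lies between two positive constants depending only on $\Omega$ and $\chi$. As $n\to\infty$ the sum tends to $D_\chi(x)$ and the error tends to $0$. Taking first $T$ and then $n$ large gives the round trip.

Now let $\ell=\sum\ell_\chi$ be any nonzero form on $E$. Among the $\chi$ with $\ell_\chi\ne0$, choose $\chi_0$ of largest Euclidean norm $\lambda$. Let $\omega$ be the unit vector with $\chi_0(\omega)=-\lambda$. There is $\lambda'\in[0,\lambda)$ with $-\chi(\omega)\le\lambda'$ for all the other such $\chi$.

Travel from $0$ to $s\omega$, perform there the right translate of a round trip for $\ell_{\chi_0}$ and $R$, and travel back. The value of $\ell$ on the change of offset is at most
$$(C-R)e^{\lambda s}+C_R(1+s)e^{\lambda's},$$
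where $C$ is independent of $R$ and $s$, and $C_R$ is independent of $s$. Take $R>C$ and then $s$ large. A final application of (4.2), which changes the offset by $O(1)$, gives a maneuver on which $\ell\le-1$.

*Case 4: $V$ is irreducible and $\dim V\ge2$.* The operators $\rho(g)/\|\rho(g)\|$ are dense in a compact group which acts irreducibly on $V$. Each matrix coefficient of this action, formed from a nonzero vector and a nonzero form, has mean zero and is not identically zero. By compactness there is $c\in(0,1)$ such that, for every unit form $\ell$ and unit vector $w$, some $k\in G$ satisfies
$$\ell(\rho(k)^{-1}w)\le-c\,\|\rho(k)^{-1}\|. \tag{4.3}$$
Choose $\Omega$ so small that $\|\rho(\omega)-1\|\le c/4$ for $\omega\in\Omega^2$.

Consider the set of $u\in V$ for which some move has value in $\Omega u$. Suppose first that it is bounded. Every state reached from $(x^0,1)$ can be moved into $\Sigma\times\Omega V$, and the composite move then has its value in a fixed compact set. So $F$ is returning.

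Otherwise there are moves, from points $x^m$, with values in $\Omega u_m$, where $|u_m|\to\infty$ and $u_m/|u_m|\to w$. Given a unit form $\ell$, choose $k$ as in (4.3). From a state in $\Sigma\times\Omega$, use (4.2) to move $L$-close to $x^m$ with fiber coordinate $\omega kb$, where $\omega\in\Omega$ and $b\in V$ is bounded independently of $m$.

Lemma 4.2 now gives a move with value $\omega_1\omega_2u_m\omega_3$, where $\omega_i\in\Omega$. The fiber coordinate becomes
$$(\omega_1\omega_2\omega_3\omega k)\cdot\big(\rho(k)^{-1}\rho(\omega_3\omega)^{-1}u_m+b\big).$$
The first factor lies in a fixed compact set. Applying (4.2) once more, we obtain a maneuver within $O(1)$ of $\rho(k)^{-1}\rho(\Omega^2)u_m$. For large $m$, on this maneuver
$$\ell\le-\tfrac c2\|\rho(k)^{-1}\|\,|u_m|+O(1)\le-1.$$

*Case 5: $V=N_i/N_{i+1}\cong\mathbb R$.* By Lemma 2.1(1), Lemma 4.5 applies. Follow one of its chains by (4.2), with $K=K_1\cup\overline\Omega$, $h=k_j$ and $k=k_{j+1}k_j^{-1}$. This leads from $\Sigma\times\Omega$ to a fiber coordinate in $\Omega(u+b)$, where
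$$|b|\le C\sum_{j<m}e^{-\chi(k_j)}$$
and $C$ does not depend on the chain. Taking $R=2C$ gives maneuvers of both signs.

In Cases 2–5, whenever maneuvers were constructed, Lemma 4.4(2) shows that $F$ is returning. This completes the induction. □

## 5. TRANSITIVE EXTENSIONS OF BASIC SETS

A *half-space* in $G$ is a set of one of the forms
$$\pi^{-1}\big([0,\infty)\big)\qquad\text{or}\qquad\pi^{-1}\big(\{s\mapsto as+b:\ b\ge0\}\big),$$
where $\pi$ is a continuous homomorphism onto $\mathbb R$ or onto $\mathrm{Aff}$, respectively. Half-spaces are proper subsemigroups with nonempty interior.

**Theorem 5.1.** *Let $\Lambda$ be an infinite basic set of a $C^2$ diffeomorphism of $X$, let $G$ be a connected amenable Lie group, and let $r>0$. Every $\beta\in C^r(X,G)$ is either cohomologous into a half-space or a $C^r$-limit of stably transitive cocycles. In particular, the transitive cocycles contain an open and dense subset of the unobstructed ones.*

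The remaining task is to derive (D2) from the absence of half-spaces.

**Lemma 5.2.** *Suppose that $\beta$ is not cohomologous into a half-space. For each $\chi$, fix periodic orbits $p_\chi^-$ and $p_\chi^+$ on whose rotation vectors $\chi$ is negative and positive, respectively. Let $\mathcal H_\chi\subset\Lambda$ be the set of points backward asymptotic to the first and forward asymptotic to the second. Then $\beta$ has arbitrarily small $C^r$ perturbations, with the same function $t$, for which $D_\chi(\mathcal H_\chi)$ positively spans $E_\chi$ for every $\chi$.*

*Proof.* Fix $\chi$, put $w_j(x)=e^{-\chi(t_j(x))}$, and normalize:
$$\widehat D(x)=D_\chi(x)\Big/\sum_{j\in\mathbb Z}w_{j+1}(x).$$
We first show that $0$ lies in the closed convex hull of $\widehat D(\mathcal H_\chi)$. If not, there are a form $\ell$ on $E_\chi$ and $\eta>0$ with $\ell\circ\widehat D\ge2\eta$ on $\mathcal H_\chi$. Put $a=e^{\chi\circ t}$ and $b=\ell\circ v_\chi$. The formula
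$$v\cdot\tau\mapsto\big(s\mapsto e^{\chi(\tau)}s+\ell(v_\chi)\big)$$
defines a homomorphism $\pi$ of $G$ onto $\mathrm{Aff}$, and $\pi(\beta(x))$ is the map $s\mapsto a(x)s+b(x)$.

We claim that for some $R>0$, all $x\in\Lambda$ and all $n\ge0$,
$$\sum_{j=0}^{n-1}w_{j+1}(x)\big(b(f^jx)-\eta\big)\ge-R\big(1+w_n(x)\big). \tag{5.1}$$
Compact pieces of the unstable manifold of $p^-_\chi$ and of the stable manifold of $p^+_\chi$ are arbitrarily dense in $\Lambda$. By the local product structure there is therefore $x'\in\mathcal H_\chi$ with
$$d(f^jx',f^jx)\le C\theta^{m_j},\qquad m_j=\min(j,n-j),\qquad 0\le j\le n,$$
whose orbit approaches the two periodic orbits at a uniform exponential rate before time $0$ and after time $n$.

Since $t$ is Hölder,
$$w_j(x')=\kappa\,w_j(x)\big(1+O(\theta^{\alpha m_j})\big)\qquad(0\le j\le n),$$
where $\kappa$ is independent of $j$ and bounded away from $0$ and $\infty$. The weights of $x'$ outside this interval have sum $O(1+w_n(x))$. Thus the inequality $\sum_{j\in\mathbb Z}w_{j+1}(x')(b(f^jx')-2\eta)\ge0$ gives
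$$\sum_{j=0}^{n-1}w_{j+1}(x)\big(b(f^jx)-2\eta+C\theta^{\alpha m_j}\big)\ge-C\big(1+w_n(x)\big).$$
We have $C\theta^{\alpha m_j}\le\eta$ except for the indices within a bounded distance of $0$ or $n$. Those indices contribute $O(1+w_n(x))$, and (5.1) follows.

Define
$$U(y)=\inf_{n\ge0}\ \frac1{w_n(x)}\Big(R+\sum_{j=0}^{n-1}w_{j+1}(x)\big(b(f^jx)-\eta\big)\Big),\qquad\text{where }x=f^{-n}y.$$
This is a Borel function. It satisfies $|U|\le R$ by (5.1), and $U\circ f\le aU+b-\eta$ by its definition.

There is also a continuous $U'$ with $aU'+b-U'\circ f>0$. Otherwise the Hahn–Banach theorem gives a probability measure $\nu$ with $\int b\,d\nu\le0$ and
$$\int(aU'-U'\circ f)\,d\nu=0$$
for all continuous $U'$. This identity extends to bounded Borel functions. Applied to $U$ it gives $\int b\,d\nu\ge\eta$, which is impossible.

Choose $Y\in\mathfrak g$ such that $\pi(\exp sY)$ is translation by $s$. The transfer function $\exp(-U'Y)$ makes $\beta$ cohomologous into a half-space. This contradiction shows that $0$ lies in the closed convex hull of $\widehat D(\mathcal H_\chi)$.

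Choose points $x^1,\dots,x^m\in\mathcal H_\chi$ on distinct orbits, with $m>\dim E_\chi$, such that the convex hull of the $\widehat D(x^i)$ passes very near $0$. Let $Y\in\mathfrak g$ project to $c\in E_\chi$, and let $\varphi$ be smooth. Multiplying $\beta$ on the left by $\exp(\varphi Y)$ adds $\varphi c$ to $v_\chi$. It changes neither $t$ nor the other components of $v$.

Each $x^i$ is isolated in the union of the chosen orbits. Using bump functions at these points, we can move the vectors $\widehat D(x^i)$ slightly and independently, so that their convex hull acquires interior. Using $\varphi=1$, we then translate all of them by a small common vector, so that $0$ becomes an interior point. Do this for each $\chi$. □

*Proof of Theorem 5.1.* Suppose that $\beta$ is not cohomologous into a half-space. Then every nonzero linear form $\ell$ on $\mathbb R^q$ is negative on some rotation vector. For otherwise (F1), applied to $\ell\circ t$, would give a function $U$, and $\exp(-UY)$ with a suitable $Y\in\mathfrak g$ would be a transfer function into a half-space.

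So the convex set of integrals of $t$ against invariant probability measures has $0$ in its interior. By (F2) we can choose a finite, nonempty family of periodic orbits whose rotation vectors positively span $\mathbb R^q$ and are as small as we like. By (2.2) we may arrange that every cocycle with the same function $t$ is bunched on their union $K_0$.

Choose the orbits $p^\pm_\chi$ in $K_0$, and perturb $\beta$ as in Lemma 5.2. Add to $K_0$ finitely many $\chi$-crossing orbits whose vectors $D_\chi$ positively span $E_\chi$, for each $\chi$. Add also one nonperiodic connecting orbit for each ordered pair of orbits in $K_0$. By Lemma 2.2, the resulting set lies in a horseshoe $\Sigma$ on which $\beta$ is bunched.

Conditions (D1) and (D2) hold on $\Sigma$, with finitely many witnesses. They persist, together with bunching, in a neighborhood $\mathcal N$ of the perturbed cocycle. By Theorem 3.2, $\Delta=G$ on an open and dense subset $\mathcal N'$ of $\mathcal N$. It remains to show that every cocycle in $\mathcal N'$ is transitive over all of $\Lambda$.

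Let $O_1,O_2\subset\Lambda\times G$ be nonempty and open. The projection of each contains a point which is asymptotic in both directions to the orbit of $p$. Add the orbits of these two points to $\Sigma$. Lemma 2.2 gives a larger horseshoe $\Sigma'$ on which the cocycle is bunched.

Enlarging the horseshoe can only enlarge $\Delta$, and it preserves (D1) and (D2). By Theorem 4.1, $F$ is transitive on $\Sigma'\times G$. This set meets both $O_1$ and $O_2$, so $F^nO_1\cap O_2\ne\varnothing$ for some $n$.

Thus the open set $\mathcal N'$ consists of transitive cocycles, and it comes arbitrarily close to the original $\beta$. □

## 6. EXAMPLES

*Example 6.1. Euclidean groups.* The group $SE(n)$, $n\ge2$, has no nontrivial homomorphism to $\mathbb R$, and hence no half-spaces. So the stably transitive cocycles are open and dense in $C^r(X,SE(n))$, for odd as well as even $n$. The same holds for every connected amenable group with compact abelianization.

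*Example 6.2. Nilpotent groups.* Here $E=0$, since $\mathrm{Aff}$ is not a quotient of $G$. The stably transitive cocycles are therefore dense in the open set of cocycles whose rotation vectors positively span $\mathbb R^q$, whatever the nilpotency class.

*Example 6.3. The affine obstruction.* Let $\Lambda$ be a horseshoe conjugate to the full $2$-shift, and let $G=\mathrm{Aff}$. Let $\beta(x)$ be $s\mapsto2s+1$ or $s\mapsto s/2+1$, according to the value of $x_0$. Then (D1) holds, but all nearby cocycles take their values in the half-space $b\ge0$. So (D2) cannot be omitted from Theorem 4.1.

*Example 6.4. Failure of the conjecture for $SL(2,\mathbb R)$.* Let $f$ be the automorphism $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ of $\Lambda=\mathbb T^2$, and let $R(s)$ be the rotation through the angle $\pi s$. The formula
$$\beta(x)=R(5x_1+2x_2)\begin{pmatrix}2&0\\0&1/2\end{pmatrix}R(-x_1)$$
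is unchanged by integer translations of $x$. It defines a uniformly hyperbolic cocycle whose expanding line field $R(x_1)\mathbb Re_1$ is not orientable. All $C^0$-nearby cocycles share these two properties. None of them is transitive, because $\|\beta_n(x)\|\to\infty$ uniformly.

Nor is any of them obstructed. A proper subsemigroup $S$ with nonempty interior is not transitive on $\mathbb{RP}^1$ [19]. So some orbit closure $Q$ of $S$ is a proper closed invariant subset of $\mathbb{RP}^1$ with nonempty interior.

Suppose that a transfer function $u$ carries one of these cocycles into $S$. The field $u(x)^{-1}Q$ is forward invariant and contains directions uniformly transverse to the contracting ones. It therefore contains the expanding line $\mathcal L(x)$. The map $x\mapsto u(x)\mathcal L(x)$ then omits a point of $\mathbb{RP}^1$, which makes $\mathcal L$ orientable, a contradiction.

## 7. QUESTIONS AND REMARKS

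7.1. **Topologies.** When $G=\overline{[G,G]}$, for example when $G=SE(n)$ with $n\ge3$, the proof does not use (F3). All the remaining conditions are then open in the Hölder topology of any exponent in $(0,\alpha]$. For these groups the transitive cocycles contain a set which is Hölder open and $C^r$ dense.

7.2. **Nonamenable groups.** Example 6.4 suggests that the obstruction should allow invariant families of subsets of $G$ which vary over $\Lambda$ and cannot be trivialized. Does the conjecture hold for all connected Lie groups in that form? Does it hold in its original form over horseshoes? Section 3 applies to every group. What is missing for $SL(3,\mathbb R)$, say, is a way to obtain bunched horseshoes and recurrence from the absence of a dominated splitting.

7.3. **Measures.** Our recurrent orbits are deliberately constructed, and need not be typical for any Gibbs measure. For which $G$ does a stably transitive extension carry an ergodic, conservative, invariant Radon measure of full support?
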